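\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}

\title{Equilibrium fluctuations for single files with heavy-tailed gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 60F17, 60G52, 31C25}
\keywords{Tagged particle, critical zero-range process, Ginzburg--Landau model, stable noise, Dirichlet forms}

\begin{document}

\begin{abstract}
We consider two conservative dynamics on $\bb Z$ whose equilibrium marginals have a power tail of index $\alpha\in(0,2)$: the critical symmetric zero-range process, and the Ginzburg--Landau model with a potential of logarithmic growth. We show that their density fluctuations converge, with dynamical exponent $1+\frac2\alpha$, to a Markov process which is reversible with respect to $\alpha$-stable noise and depends only on the tails. We deduce an invariance principle with Hurst index $\frac1{2+\alpha}$ for the current at the origin, that is, for a tagged particle in the associated single file. The limit has the covariance of a fractional Brownian motion, but it is not Gaussian: its tail exponent is $4+2\alpha$.
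\end{abstract}

\maketitle

\section{Introduction}

A \emph{single file} is a system of particles on the line which diffuse but cannot pass each other. The gaps between consecutive particles form a conservative system, and the displacement of a tagged particle is, up to a sign, the current of this system through one bond. Since the works of Harris \cite{Har} and Arratia \cite{Arr}, this displacement has been known to be of order $t^{1/4}$ in the basic examples. Convergence to a fractional Brownian motion of Hurst index $\frac14$ was proved in \cite{RV,PS} for the exclusion process, and in \cite{DT,HJV} for the leftmost particle of Atlas models. See \cite{Tsu} for the joint limit of all the particles. In each of these works the sums of gaps have Gaussian fluctuations, and the limit is a functional of a linear stochastic heat equation.

One may ask what replaces this picture when the gaps have infinite variance. This happens at the phase transition of a standard model of condensation, the zero-range process with rate $g(k)=1+\frac bk$ \cite{Eva,GSS}. Its critical invariant measure is a product of laws which decay like $k^{-b}$, and their variance is infinite for $b\le3$. The statics near the transition are described in \cite{AGL1}, and the motion of the condensate above the transition in \cite{BL,AGL2}. The dynamics at the transition were studied numerically in \cite{God}. On the basis of a scaling theory, Chakraborty, Pradhan and Jain \cite{CPJ} predicted that, for a range of parameters, the variance of the critical current grows like a power of $t$ whose exponent exceeds $\frac12$ and varies continuously. We are not aware of a published proof of this prediction, or of a description of the limiting law.

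In this article we solve this problem for $1<b<3$. The variance of the current is asymptotic to $\sigma^2t^{2/(b+1)}$, with $0<\sigma<\infty$. The rescaled current converges in path space to a self-similar process whose marginals have tail exponent $2(b+1)$, and the density field converges to a Markov process which we identify. The limits are universal: they do not see the details of the rates, and the same proof applies to interfaces with non-convex potentials such as $\log(1+m^2)$. The Hurst index $\frac1{b+1}$ is the one suggested by dimensional analysis. Our contribution is the existence, uniqueness and description of the limits.

The classical route to equilibrium fluctuations is the Boltzmann--Gibbs principle \cite{BR}, which replaces the instantaneous current by a multiple of the density gradient. In our setting the multiple is zero, because the compressibility is infinite, and no linear equation is available. We pass to the limit in the Dirichlet forms instead, following the scheme of \cite{Mos,KS}. The obstacle in this scheme is well known. Limits of functions of bounded energy are only differentiable in a weak sense, and smooth functions need not be dense among them \cite{Zhi}. When the measures are log-concave one can appeal to \cite{ASZ}. Otherwise the density statement may have to be assumed, as in \cite{AvR}. Stable noise is far from log-concave, and the main step of this article is to prove density for it. We use a random linear map which factors through finitely many block masses, is close to the identity and, after the addition of independent noise, preserves the stable law exactly. It plays the role of Mehler's formula in Gaussian analysis.

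A second difficulty is tightness of the current. The direct estimate gives moments of order less than $2+\alpha$, while Kolmogorov's criterion needs more than $2+\alpha$. We double the exponent by observing that the current can only be caught at an intermediate value when both sides of the origin carry a large mass.

Section \ref{s2} introduces the models and states the results. Section \ref{s3} contains the density theorem and does not involve the dynamics. The main theorems are proved in Section \ref{s4}, and Section \ref{s5} comments on their scope.

\section{Notation and definitions}\label{s2}

\subsection{The models}
Fix $\alpha\in(0,2)$, $c_+>0$ and $c_-\ge0$. We treat two processes $\{\eta_t(x);t\ge0,x\in\bb Z\}$ at the same time.

\smallskip
\noindent\textbf{(ZR)} Let $p$ be a strictly positive probability on $\{0,1,2,\dots\}$ such that $k^{1+\alpha}p(k)\to c_+$, and let $c_-=0$. Define the bounded function $g$ by $g(0)=0$ and $g(k)=p(k-1)/p(k)$. A particle jumps from $x$ to each of its two neighbors at rate $g(\eta(x))$. We write $J_t(x)$ for the number of jumps from $x$ to $x+1$, minus the number of jumps from $x+1$ to $x$, up to time $t$. The rate $g(k)=1+\frac bk$ corresponds to $\alpha=b-1$.

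\smallskip
\noindent\textbf{(GL)} Let $p=e^{-V}$ be a probability density on $\bb R$, where $V$ is smooth, $V'$ and $V''$ are bounded, and $|m|^{1+\alpha}p(m)\to c_\pm$ as $m\to\pm\infty$. Given independent Brownian motions $B_t(x)$, let $J_0=0$ and
\[
dJ_t(x)=\big(V'(\eta_t(x))-V'(\eta_t(x+1))\big)dt+\sqrt2\,dB_t(x),\qquad d\eta_t(x)=dJ_t(x-1)-dJ_t(x).
\]

In both cases $\eta_0$ has law $\nu=p^{\otimes\bb Z}$, which is reversible. In (ZR) one may view $\eta(x)$ as the number of holes between particles $x-1$ and $x$ of an exclusion process, in which a particle steps into an adjacent gap of length $k$ at rate $g(k)$. Then $-J_t(x)$ is the displacement of particle $x$. In (GL), $-J_t(x)$ is the increment of the height at $x$ of an interface with slopes $\eta$.

Let $\delta_x$ be the configuration with a single particle, at $x$. Define
\[
\nabla_xF(\eta)=F(\eta+\delta_{x+1})-F(\eta+\delta_x)\ \text{ in (ZR)},\qquad
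\nabla_xF=\big(\partial_{\eta(x+1)}-\partial_{\eta(x)}\big)F\ \text{ in (GL)},
\]
the latter in the weak sense. Both processes are limits of the dynamics restricted to finite intervals, see \cite{And,Fun}. The Dirichlet forms of the restricted dynamics increase to
\begin{equation}\label{dir}
\mc D(F)=\sum_{x\in\bb Z}\int(\nabla_xF)^2d\nu .
\end{equation}
By the monotone convergence theorem for closed forms \cite{Sim}, the Dirichlet form of $\eta_t$ is $\mc D$, defined on all $F\in L^2(\nu)$ for which the sum is finite.

\subsection{The fluctuation fields}
Let $n\ge1$ be a real scaling parameter. The mass of $n$ sites fluctuates on the scale $n^{1/\alpha}$, while the average of the currents through $n$ bonds is at most of order $\sqrt{t/n}$. We therefore set
\[
a_n=n^{1/\alpha},\qquad T_n=na_n^2,\qquad H=\frac1{2+\alpha},
\]
so that $a_n=T_n^H$. A \emph{test function} is a bounded, piecewise continuous $f:\bb R\to\bb R$ of compact support. With $\rho(s)=\int\eta(0)\one\{|\eta(0)|\le s\}d\nu$, define
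\[
\xi^n_t(f)=\frac1{a_n}\sum_{x\in\bb Z}\big(\eta_{tT_n}(x)-\rho(a_n)\big)f\big(\tfrac xn\big),\qquad
J^n_t=\frac1{a_n}J_{tT_n}(0).
\]

\subsection{The scaling limit}
Let $\pi(m)=c_\pm|m|^{-1-\alpha}$ for $\pm m>0$, and let $\bb M=\{m\ne0;\pi(m)>0\}$. Let $\omega=\sum_i\delta_{(x_i,m_i)}$ be a Poisson process on $\bb R\times\bb M$ of intensity $dx\,\pi(m)dm$, and let $\mu$ be its law. We call $(x_i,m_i)$ an \emph{atom} of position $x_i$ and mass $m_i$. The \emph{stable noise} is
\[
\xi(f)=\lim_{\delta\to0}\Big(\sum_{|m_i|>\delta}m_if(x_i)-\int f(x)dx\int_{\delta<|m|\le1}m\pi(m)dm\Big).
\]
We write $\xi(I)=\xi(\one_I)$ for an interval $I$. A \emph{cylinder function} has the form $F=\Phi(\xi(f_1),\dots,\xi(f_k))$, where $f_i\in C_c^\infty(\bb R)$ and $\Phi$ is bounded together with all its derivatives. For such $F$ we put
\[
\nabla F(z)=\sum_{i=1}^k\partial_i\Phi\big(\xi(f_1),\dots,\xi(f_k)\big)f_i'(z),\qquad
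\mc E(F)=E\int_{\bb R}\nabla F(z)^2dz .
\]
We will see in Section \ref{s3.1} that $\mc E$ is well defined and closable in $L^2(\mu)$. Let $\mc H$ be the domain of its closure. By the chain rule the closure is a Dirichlet form, and $\mc E(1)=0$. It therefore generates a symmetric Markov semigroup $P_t$. We denote by $\{\omega_t;t\ge0\}$ the associated stationary process and by $\xi_t$ the noise of $\omega_t$. Its law depends only on $(\alpha,c_+,c_-)$.

\begin{theorem}\label{t1}
In both models, the finite-dimensional distributions of $\xi_t^n(f)$, indexed by $t\ge0$ and test functions $f$, converge as $n\to\infty$ to those of $\xi_t(f)$. For $f\in C_c^\infty(\bb R)$ the convergence holds in the Skorokhod topology, and the limit has continuous paths.
\end{theorem}

For $L\ge1$ let $f_L(x)=(1-\frac xL)\one\{0<x\le L\}$.

\begin{theorem}\label{t2}
The limit $\mc J_t=\lim_{L\to\infty}(\xi_t(f_L)-\xi_0(f_L))$ exists in probability and has a continuous version. In both models:
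\begin{itemize}
\item[i)] As $T\to\infty$, $\{T^{-H}J_{Tt}(0);t\ge0\}$ converges in distribution to $\{\mc J_t;t\ge0\}$ in the Skorokhod topology. The moments of order less than $4+2\alpha$ converge.
\item[ii)] The process $\mc J$ is $H$-self-similar with stationary increments. There is $c>0$, and for every $\epsilon>0$ there is $C_\epsilon$, such that
\[
c\lambda^{-4-2\alpha}\le P(|\mc J_1|\ge\lambda)\le C_\epsilon\lambda^{-4-2\alpha+\epsilon}\qquad\text{for all large }\lambda .
\]
\item[iii)] $\Var J_t(0)\sim\sigma^2t^{2/(2+\alpha)}$ as $t\to\infty$, where $\sigma^2=E[\mc J_1^2]\in(0,\infty)$.
\end{itemize}
\end{theorem}

In particular $\mc J$ has the covariance of a fractional Brownian motion, but $\mc J_1$ is not Gaussian.

\section{On weak gradients of functionals of stable noise}\label{s3}

In this section $\|\cdot\|$ is the norm of $L^2(\mu)$ or of $L^2(\mu\otimes dz)$, according to the context. We fix a probability density $\kappa\in C_c^\infty((1,2))$. We will use Mecke's formula \cite[Chapter 4]{LP},
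\[
E\sum_i\Psi\big(\omega-\delta_{(x_i,m_i)},x_i,m_i\big)=\iint E\,\Psi(\omega,x,m)\,\pi(m)\,dm\,dx,
\]
and its version for pairs of distinct atoms.

\subsection{Integration by parts}\label{s3.1}
We say that $F\in L^2(\mu)$ has \emph{weak gradient} $G\in L^2(\mu\otimes dz)$ if, for $\mu\otimes dx\,dx'$-almost every $(\omega,x,x')$,
\begin{equation}\label{weak}
(\partial_{m'}-\partial_m)F(\tilde\omega)=\int_x^{x'}G(\tilde\omega,z)dz,\qquad\tilde\omega=\omega+\delta_{(x,m)}+\delta_{(x',m')},
\end{equation}
in the sense of distributions in $(m,m')\in\bb M^2$. By Mecke's formula both sides make sense and do not depend on the versions of $F$ and $G$.

Take $\varphi,\psi,u\in C_c^\infty(\bb R\times\bb M)$ with $u\ge0$. Write $\varphi_i=\varphi(x_i,m_i)$, and similarly for the other functions. Define
\begin{equation}\label{AB}
\begin{gathered}
w_{ij}=\frac{\exp\{-\sum_{l\ne i,j}u_l\}}{\pi(m_i)\pi(m_j)},\qquad
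B=\sum_{i\ne j}w_{ij}\big((\partial_m\varphi)_i\psi_j-\varphi_i(\partial_m\psi)_j\big),\\
A(z)=\sum_{i\ne j}w_{ij}\varphi_i\psi_j\big(\one\{z>x_i\}-\one\{z>x_j\}\big).
\end{gathered}
\end{equation}
Laplace functionals determine finite signed measures on configurations. Hence, by Mecke's formula, \eqref{weak} is equivalent to
\begin{equation}\label{ibp}
E[FB]=E\int G(z)A(z)dz\qquad\text{for all }\varphi,\psi,u .
\end{equation}

This relation is stable under $L^2$ limits. The weak gradient is unique, because \eqref{weak} determines the integral of $G$ between any two atoms, and the positions of the atoms are dense. Adding the atom $(x,m)$ increases $\xi(f)$ by $mf(x)$, so a cylinder function $F$ has weak gradient $\nabla F$. It follows that $\mc E$ is well defined and closable, and that every $F\in\mc H$ has a weak gradient $\nabla F$ with $\mc E(F)=\|\nabla F\|^2$. The goal of this section is the converse.

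\begin{proposition}\label{HW}
Every bounded function which has a weak gradient belongs to $\mc H$.
\end{proposition}

We will use the following property of closed forms: an $L^2$ limit of elements of $\mc H$ with bounded energies is in $\mc H$, and its energy is at most the lower limit of the energies.

\subsection{Localization}
Let $\mc F_R$ be generated by the atoms with position in $(-R,R)$.

\begin{lemma}\label{loc}
Let $F$ be bounded with weak gradient $G$. For each $R\ge1$ there are a bounded function $F_R$ and a process $\{D_R(\omega,x);|x|\le R\}$, absolutely continuous in $x$, both $\mc F_R$-measurable, such that:
\begin{itemize}
\item[i)] For almost every $(\omega,x)$ with $|x|<R$,
\[
\partial_mF_R(\omega+\delta_{(x,m)})=D_R(\omega+\delta_{(x,m)},x)
\]
as distributions in $m$, on $(0,\infty)$ if $c_-=0$ and on the whole of $\bb R$ if $c_->0$.
\item[ii)] $\|\partial_xD_R\|\le C\|G\|$, with $C$ independent of $R$.
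\item[iii)] $F_R\to F$ and $D_R(\cdot,\pm R)\to0$ in $L^2(\mu)$ as $R\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Define
\[
Z_+(z)=\sum_i\frac{\kappa(m_i)}{\pi(m_i)}\one\{\max(z,R)<x_i<R+1\},\qquad Z_+=Z_+(R).
\]
Let $Z_+'$ be defined as $Z_+$ with $\kappa'$ in place of $\kappa$, and let $Z_-$ be the analogue of $Z_+$ in $(-R-1,-R)$. The three objects $Z_-$, $(Z_+(\cdot),Z_+')$ and $\mc F_R$ are independent. Moreover $EZ_\pm=1$, $EZ_+'=0$, and the second moments do not depend on $R$. Put
\[
F_R=E[FZ_-Z_+|\mc F_R],\qquad
D_R(x)=-E\Big[Z_-\Big(FZ_+'+\int_x^{R+1}G(z)Z_+(z)dz\Big)\Big|\mc F_R\Big].
\]
By Mecke's formula, the weight $Z_+$ amounts to adding an atom $(x',m')$ with $x'$ uniform in $(R,R+1)$ and $m'$ of density $\kappa$. Multiply \eqref{weak} by $\kappa(m')Z_-$, and integrate over $(x',m')$ and over the atoms outside $(-R,R)$. This gives i) on $\bb M$.

We have $\partial_xD_R(x)=E[G(x)Z_-Z_+|\mc F_R]$, so ii) follows from the conditional Cauchy--Schwarz inequality. Let $F^\perp=F-E[F|\mc F_R]$. Since $EZ_\pm=1$ and $EZ'_+=0$, the same inequality gives
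\[
\|F_R-F\|\le C\|F^\perp\|,\qquad
\|D_R(R)\|\le C\|F^\perp\|+C\Big(E\int_R^{R+1}G^2dz\Big)^{1/2},
\]
and both bounds vanish as $R\to\infty$. Exchanging left and right produces a second continuous process which satisfies i) on $\bb M$. It agrees with $D_R$ at the positions of the atoms, hence everywhere. Therefore $\|D_R(-R)\|\to0$ as well.

It remains to cross $m=0$ when $c_->0$. Let $D^*=\sup_x|D_R(x)|$, which is in $L^2(\mu)$. Then
\[
E\int_{-R}^R\int_{-1}^1D^*(\omega+\delta_{(x,m)})\,dm\,dx=E\Big[D^*\sum_i\frac{\one\{|x_i|<R,|m_i|<1\}}{\pi(m_i)}\Big]<\infty .
\]
Thus the absolutely continuous version of $m\mapsto F_R(\omega+\delta_{(x,m)})$ has an integrable derivative near $0$, and it has limits $F^\pm(\omega,x)$ as $m\to0^\pm$. For an interval $I\subseteq(-R,R)$, $u$ as in \eqref{AB} and small $\delta$,
\[
\frac1\delta\int_I\int_0^\delta E\big[e^{-\omega(u)}F_R(\omega+\delta_{(x,m)})\big]dm\,dx
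=E\Big[e^{-\omega(u)}F_R\sum_i\frac{\one\{x_i\in I,\,0<m_i<\delta\}}{\delta\pi(m_i)}\Big].
\]
The last sum has mean $|I|$ and variance $O(\delta^\alpha)$. Letting $\delta\to0$ we get $F^+(\omega,x)=F_R(\omega)$ almost everywhere. The same holds for $F^-$, so there is no jump at $0$.
\end{proof}

\subsection{A linear resampling of the noise}
We now cut $(-R,R)$ into small blocks and replace the noise in each block by a single atom, whose mass is an affine function of the mass of the block. The new atoms must be part of a Poisson process of law $\mu$. Blocks of a fixed length do not allow this in general, because a stable density may exceed its own tail asymptotics. We dilute the excess by spreading the lengths over many scales.

Let $\epsilon>0$ be small and $\Lambda=\log\frac1\epsilon$. Let $\ell$ have density $\bar\ell\Lambda^{-1}\ell^{-2}$ on $[\epsilon^2,\epsilon]$, where $\bar\ell$ is the normalizing constant. Notice that $E\ell=\bar\ell$. Let $S$ be distributed as $\xi((0,1])$. By scaling, the mass of an interval of length $\ell$ is distributed as $\ell^{1/\alpha}S+d_\ell$, where $d_\ell$ is deterministic and $d_\ell\to0$ as $\ell\to0$. Since $\alpha<2$, we can fix
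\[
\tfrac12<\beta<\beta'<\tfrac1\alpha,\qquad K=\Lambda^\beta .
\]

\begin{lemma}\label{dom}
Let $\ell$, $S$ and $\zeta$ be independent, with $\zeta$ of density $\kappa$. There is $a=a(\epsilon)\in(0,1]$, with $a\to1$ as $\epsilon\to0$, such that the density $\varrho$ of $a\ell^{1/\alpha}(S+K+\zeta)$ satisfies $\varrho\le\bar\ell\pi$ on $\bb M$. If $c_-=0$, then $P(S+K\le1)$ vanishes faster than any power of $\epsilon$.
\end{lemma}

\begin{proof}
Let $r\pi$ be the density of $S+K+\zeta$ on $\bb M$. The density of $S$ is asymptotic to $\pi(s)$ as $|s|\to\infty$ in $\bb M$, see \cite[Chapter 2]{Zol}. Since $K=o(\Lambda^{\beta'})$, the supremum of $r(s)$ over $|s|\ge\Lambda^{\beta'}$ tends to $1$. On the other hand,
\[
\int_{s\in\bb M,\,|s|\le\Lambda^{\beta'}}r(s)\frac{ds}{|s|}\le C\Lambda^{\alpha\beta'}\int_{\bb M}r\pi\,ds\le C\Lambda^{\alpha\beta'} .
\]
By the homogeneity of $\pi$, uniformly in $m\in\bb M$ and $a$,
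\[
\frac{\varrho(m)}{\bar\ell\pi(m)}=\frac{a^\alpha}\Lambda\int_{\epsilon^2}^\epsilon r\Big(\frac m{a\ell^{1/\alpha}}\Big)\frac{d\ell}\ell\le a^\alpha\big(1+o(1)+C\Lambda^{\alpha\beta'-1}\big).
\]
As $\alpha\beta'<1$, the first claim follows. If $c_-=0$, the L\'evy--Khintchine formula gives $Ee^{-sS}\le e^{Cs^2}$ for $s\ge0$. Hence $P(S+K\le1)\le e^{-c(K-1)^2}$, and we recall that $2\beta>1$.
\end{proof}

Fix $R$. The following objects are independent of each other and of $\omega$:
\begin{itemize}
\item copies $\ell_j$ of $\ell$ and $\zeta_j$ of $\zeta$, for $j\ge1$;
\item the points $U_1<\dots<U_N$ of a Poisson process of rate $1/\bar\ell$ in $(-R,R)$;
\item a Poisson process $\omega''$ on $\bb R\times\bb M$ of intensity $\pi(m)-\bar\ell^{-1}\varrho(m)\one\{|x|<R\}$.
\end{itemize}
We put $U_0=-R$, $U_{N+1}=R$ and $y_j=-R+\ell_1+\dots+\ell_j$ for $j\ge0$. Define
\[
M_j=\xi((y_{j-1},y_j]),\qquad S_j=\frac{M_j-d_{\ell_j}}{\ell_j^{1/\alpha}},\qquad Y_j=a\ell_j^{1/\alpha}(S_j+K+\zeta_j),
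\]
\[
\omega'=\omega''+\sum_{j\le N,\ Y_j\in\bb M}\delta_{(U_j,Y_j)} .
\]
The $Y_j$ are independent with density $\varrho$, and they are independent of the $U_j$. By the marking and superposition theorems, \emph{$\omega'$ has law $\mu$}.

\begin{lemma}\label{close}
For any $\mc F_R$-measurable $F\in L^2(\mu)$, $E[(F(\omega')-F(\omega))^2]\to0$ as $\epsilon\to0$.
\end{lemma}

\begin{proof}
The sequences $U_j$ and $y_j$ follow random walks started at $-R$, whose steps have mean $\bar\ell$ and variance at most $\epsilon\bar\ell$. Since $N$ is of order $1/\bar\ell$, Kolmogorov's inequality shows that $\max_{j\le N}|U_j-y_j|\to0$ and $y_N\to R$ in probability.

Let $(x,m)$ be an atom of $\omega$ with $|x|<R$, and let $j$ be the index of the block which contains $x$. With probability tending to one, $j\le N$. The blocks have length at most $\epsilon$, and the stable process $y\mapsto\xi((-R,y])$ is c\`adl\`ag with a jump $m$ at $x$. Therefore $M_j\to m$. Since $\epsilon^{1/\alpha}K\to0$, we get $(U_j,Y_j)\to(x,m)$ in probability. Distinct atoms eventually belong to distinct blocks.

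Thus, for non-negative $u\in C_c((-R,R)\times\bb M)$, $(\omega(u)-\omega'(u))^+\to0$ in probability, and also in $L^1$ by dominated convergence. As $E\omega(u)=E\omega'(u)$, it follows that $\omega'(u)\to\omega(u)$ in $L^1$. This proves the lemma for bounded Lipschitz functions of finitely many $\omega(u)$. These functions are dense, and both $\omega$ and $\omega'$ have law $\mu$, so the general case follows.
\end{proof}

Let $\tau_\theta$ be the translation of all the positions by $-\theta$.

\begin{lemma}\label{smooth}
Let $F=F_R$ and $D=D_R$ be as in Lemma \ref{loc}, and let $w\in(0,1)$. Then $\bar F=\frac1w\int_0^wF\circ\tau_\theta\,d\theta$ belongs to $\mc H$, and
\begin{equation}\label{energy}
\mc E(\bar F)^{1/2}\le\sqrt2\,\|\partial_xD\|+w^{-1/2}\big(\|D(-R)\|+\|D(R)\|\big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a smooth function of the block masses.}
Let $\chi:\bb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\Theta=\prod_{j\le N}\chi(S_j+K)$ if $c_-=0$, and $\Theta=1$ otherwise. Write $\varsigma=(N,\ell_1,\dots,\ell_N)$ and $M=(M_1,\dots,M_N)$. Denote by $\langle\cdot\rangle$ the integration over the $U_j$, the $\zeta_j$ and $\omega''$, with $\varsigma$ and $M$ fixed. For $M\in\bb R^N$ define
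\[
\Phi_\varsigma(M)=\Theta\,\langle F(\omega')\rangle .
\]
Integration over $\zeta_j$ is a convolution in the variable $M_j$. Hence $\Phi_\varsigma$ is bounded together with all its derivatives, and $|\partial_j\Phi_\varsigma|\le C\epsilon^{-2/\alpha}$.

If $c_-=0$ and $\Theta\ne0$, then $Y_j>0$ for every value of $\zeta_j$ in the support of $\kappa$. Since $\omega'$ has law $\mu$, Mecke's formula shows that $(\omega'-\delta_{(U_j,Y_j)},U_j)$ almost surely avoids the exceptional set in Lemma \ref{loc} i). We may therefore integrate by parts in $\zeta_j$, in both cases. As $\partial Y_j/\partial M_j=a$, almost surely
\[
\partial_j\Phi_\varsigma=a\Theta\langle D(\omega',U_j)\rangle+\langle F(\omega')\rangle\partial_j\Theta .
\]
For $0\le j\le N$ let $\Delta_j=\partial_{j+1}-\partial_j$, with the convention $\partial_0=\partial_{N+1}=0$. Then $\Delta_j\Phi_\varsigma=b_j^1+b_j^2+b_j^3$, where
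\[
b_j^1=a\Theta\Big\langle\int_{U_j}^{U_{j+1}}\partial_xD(\omega',x)dx\Big\rangle,\qquad
b_j^3=\langle F(\omega')\rangle\Delta_j\Theta,
\]
\[
b_j^2=a\Theta\big\langle\one\{j=0\}D(\omega',-R)-\one\{j=N\}D(\omega',R)\big\rangle .
\]

\emph{Step 2: averaging the endpoints of the blocks.}
Let $M^\theta=M\circ\tau_\theta$, and let $E_\varsigma$ denote the expectation over $\varsigma$ alone. Define
\[
F_\epsilon(\omega)=\frac1w\int_0^wE_\varsigma\big[\Phi_\varsigma(M^\theta)\big]d\theta .
\]
We claim that $F_\epsilon\in\mc H$ and that
\begin{equation}\label{grad}
\nabla F_\epsilon(z)=\frac1wE_\varsigma\sum_{j=0}^N\one\{0<z-y_j<w\}\,\Delta_j\Phi_\varsigma(M^{z-y_j}).
\end{equation}
Fix $\varsigma$ and convolve the indicators of the blocks with a mollifier $\iota_\delta$. This turns $M^\theta$ into a vector $M^{\theta,\delta}$, and $\Phi_\varsigma(M^{\theta,\delta})$ is a cylinder function. Its average over $\theta$ is in $\mc H$ and has gradient
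\[
\frac1w\int_0^w\sum_{j=0}^N\Delta_j\Phi_\varsigma(M^{\theta,\delta})\,\iota_\delta(z-y_j-\theta)\,d\theta .
\]
This expression is bounded and supported in a bounded interval, uniformly in $\delta$. By the stochastic continuity of $\xi$, it converges in $L^2(\mu\otimes dz)$ as $\delta\to0$, and the limit is \eqref{grad} without $E_\varsigma$. For fixed $\epsilon$ and $w$ the norm of the limit is $O(N+1)$, so we can average over $\varsigma$ in $\mc H$. This proves the claim.

The expression $E_\varsigma[\Phi_\varsigma(M)]$ equals $E[\Theta F(\omega')|\omega]$. Since $EN\le2R\epsilon^{-2}$, Lemma \ref{dom} gives $P(\Theta\ne1)\to0$. By Lemma \ref{close}, $F_\epsilon\to\bar F$ in $L^2(\mu)$.

\emph{Step 3: the energy.}
Let $G^1,G^2,G^3$ be the contributions of $b^1,b^2,b^3$ to \eqref{grad}. Given $\varsigma$, each $M^\theta$ has the law of $M$. Minkowski's and Jensen's inequalities then give
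\[
\|G^2\|\le w^{-1/2}\big(\|D(-R)\|+\|D(R)\|\big),\qquad
\|G^3\|\le Cw^{-1/2}E[N+1]\,\epsilon^{-2/\alpha}P(S+K\le1)^{1/2}.
\]
The second bound tends to $0$ if $c_-=0$, while $G^3=0$ if $c_->0$.

We have $\langle U_{j+1}-U_j\rangle=\frac{2R}{N+1}$. By the Cauchy--Schwarz inequality,
\[
(b_j^1)^2\le\frac{2R}{N+1}\gamma_j(\varsigma,M),\qquad
\gamma_j=\Big\langle\int_{U_j}^{U_{j+1}}(\partial_xD(\omega',x))^2dx\Big\rangle .
\]
Write $\one_j=\one\{0<z-y_j<w\}$. A second application of the same inequality yields
\[
G^1(z)^2\le\Big(\frac1wE_\varsigma\sum_{j=0}^N\one_j\frac{2R}{N+1}\Big)\Big(\frac1wE_\varsigma\sum_{j=0}^N\one_j\,\gamma_j(\varsigma,M^{z-y_j})\Big).
\]
The sequence $\{y_j;j\ge0\}$ is independent of $N$, and $E\frac{2R}{N+1}\le\bar\ell$. By Wald's identity, the expected number of $y_j$ in an open interval of length $w$ is at most $(w+\epsilon)/\bar\ell$. Hence the first factor is at most $2$ for $\epsilon\le w$. The integral of the second factor with respect to $\mu\otimes dz$ is $E\sum_j\gamma_j$. This equals $\|\partial_xD\|^2$, because $\omega'$ has law $\mu$. Therefore $\|G^1\|^2\le2\|\partial_xD\|^2$, and we conclude by letting $\epsilon\to0$.
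\end{proof}

\begin{proof}[Proof of Proposition \ref{HW}]
Let $F$ be bounded with weak gradient $G$. Apply Lemma \ref{smooth} to $F_R$ and let $R\to\infty$ with $w$ fixed. By Lemma \ref{loc} the boundary terms in \eqref{energy} disappear. Thus $\frac1w\int_0^wF\circ\tau_\theta\,d\theta$ is in $\mc H$, with energy at most $C\|G\|^2$. These averages converge to $F$ in $L^2(\mu)$ as $w\to0$, so $F\in\mc H$.
\end{proof}

\section{Proofs}\label{s4}

We first estimate the currents and deduce tightness. Then we use Proposition \ref{HW} to identify the limit of the semigroups, which proves Theorem \ref{t1}. Finally we recover the current from the density field and bound its tail from below. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable.

\subsection{The continuity relation and the two martingale decompositions}
Conservation of mass means that $\eta_t(x)-\eta_0(x)=J_t(x-1)-J_t(x)$. For $h:\bb Z\to\bb R$ of finite support this gives
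\begin{equation}\label{cont}
\sum_xh(x)\big(\eta_t(x)-\eta_0(x)\big)=\sum_x\big(h(x+1)-h(x)\big)J_t(x).
\end{equation}
The next lemma is an $L^q$ version of the bound on weighted sums of currents in \cite[Section 4]{HJV}. We obtain it from the forward-backward decomposition of \cite{LZ}.

\begin{lemma}\label{cur}
Let $c:\bb Z\to\bb R$ have finite support and let $Q_t=\sum_xc(x)J_t(x)$. For any $q\ge2$,
\[
\Big\|\sup_{s\le t}|Q_s|\Big\|_q\le C_q\Big(\Big(t\sum_xc(x)^2\Big)^{1/2}+\max_x|c(x)|\Big).
\]
\end{lemma}

\begin{proof}
Write $g=V'$ in (GL), and let $v(\eta)=\sum_xc(x)(g(\eta(x))-g(\eta(x+1)))$. The process $\mc M_s=Q_s-\int_0^sv(\eta_r)dr$ is a martingale. Its predictable quadratic variation is at most $Cs\sum_xc(x)^2$, and its jumps are at most $\max|c|$. By reversibility, $\{(\eta_{t-s},J_{t-s}-J_t);s\le t\}$, made right-continuous, has the law of $\{(\eta_s,J_s);s\le t\}$. Therefore
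\[
\hat{\mc M}_s=Q_{t-s}-Q_t-\int_{t-s}^tv(\eta_r)dr
\]
has the law of $\mc M$, with the same convention. The integrals cancel in the identity $2Q_s=\mc M_s+\hat{\mc M}_{t-s}-\hat{\mc M}_t$. The claim follows from the Burkholder--Rosenthal inequality.
\end{proof}

\subsection{Tightness}
Let us abbreviate $J_t=J_t(0)$. The bisection in the following proof resembles the one behind the maximal inequalities of \cite[Section 10]{Bil}.

\begin{proposition}\label{tail}
For every $\gamma\in(1,2)$ there is $C$ such that, for all $t\ge1$ and $\lambda>0$,
\[
P(|J_t|>\lambda)\le C\big(t\lambda^{-2-\alpha}\big)^\gamma .
\]
In particular, $\|J_t\|_q\le C_qt^H$ for $q<4+2\alpha$ and $t\ge1$.
\end{proposition}

\begin{proof}
We first prove that, for $t\ge1$, $s>0$ and $z=ts^{-2-\alpha}$,
\begin{equation}\label{step}
P\big(|J_t|>\max\{|J_{t/2}|,|J_t-J_{t/2}|\}+4s\big)\le Cz^\gamma .
\end{equation}
We may assume that $z<1$, and then $s>1$. Let $k=\lceil s^\alpha z^{\gamma/2}\rceil$ and define
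\[
Q_r^\pm=\frac1k\sum_{x=0}^{k-1}J_r(\pm x),\qquad
X_r^+=\sum_{x=1}^{k-1}\big(1-\tfrac xk\big)\big(\eta_r(x)-\rho(s)\big).
\]
Define $X_r^-$ as $X_r^+$, with $\eta_r(1-x)$ in place of $\eta_r(x)$. By \eqref{cont},
\begin{equation}\label{two}
J_r=Q_r^++X_r^+-X_0^+=Q_r^--X_r^-+X_0^- .
\end{equation}

We have $t/k\le s^2z^{1-\gamma/2}$ and $s^{-2-\alpha}\le z$. Lemma \ref{cur} with $q$ large gives
\[
P\Big(\sup_{r\le t}|Q_r^\pm|>s\Big)\le C_q\big(z^{1-\gamma/2}+s^{-2}\big)^{q/2}\le Cz^\gamma .
\]
Truncating the variables $\eta_r(x)$ at level $s$ and using Chebyshev's inequality, we get
\[
P(|X_r^\pm|>s)\le(k-1)\Big(P(|\eta_0(0)|>s)+s^{-2}E\big[\eta_0(0)^2;|\eta_0(0)|\le s\big]\Big)\le C(k-1)s^{-\alpha}\le Cz^{\gamma/2}.
\]
For fixed $r$, the variables $X_r^+$ and $X_r^-$ are independent. Hence, outside an event of probability $Cz^\gamma$, at each of the times $r=0,\frac t2,t$ we have $|Q_r^\pm|\le s$ and $\min\{|X_r^+|,|X_r^-|\}\le s$. By \eqref{two}, each of $J_0=0$, $J_{t/2}$ and $J_t$ is then within $2s$ of one of the two numbers $-X_0^+$ and $X_0^-$. Two of these three values are therefore within $4s$ of each other. In each of the three possible cases $|J_t|\le\max\{|J_{t/2}|,|J_t-J_{t/2}|\}+4s$, which proves \eqref{step}.

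Since $J$ has stationary increments, \eqref{step} implies
\[
P(|J_t|>\lambda)\le2P(|J_{t/2}|>\lambda-4s)+C(ts^{-2-\alpha})^\gamma .
\]
We iterate this bound at the times $t_j=2^{-j}t$, with $s_j=\lambda/(16(j+1)^2)$, and stop at the first $j_*$ such that $t_{j_*}<1$. As $4\sum_js_j\le\lambda/2$ and $2^{j_*}\le2t$,
\[
P(|J_t|>\lambda)\le2tP\big(|J_{t_{j_*}}|>\tfrac\lambda2\big)+C(t\lambda^{-2-\alpha})^\gamma\sum_{j\ge0}2^{(1-\gamma)j}(j+1)^{2\gamma(2+\alpha)} .
\]
The series converges because $\gamma>1$. By Lemma \ref{cur} the first term is at most $Ct\lambda^{-\gamma(2+\alpha)}$, and $t\le t^\gamma$.
\end{proof}

\begin{proposition}\label{tight}
The processes $J^n_t$, and the processes $\xi_t^n(f)$ for $f\in C_c^\infty(\bb R)$, are tight in the Skorokhod topology. Their limit points have continuous paths.
\end{proposition}

\begin{proof}
Let $W^n_t$ be $J^n_t$ or $\xi_t^n(f)-\xi^n_0(f)$. In the first case put $\theta=H$ and take $q\in(2+\alpha,4+2\alpha)$. In the second case put $\theta=\frac12$ and $q=4$. In both cases $q\theta>1$, the increments of $W^n$ are stationary, and
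\[
\|W^n_t\|_q\le Ct^\theta\quad\text{for }t\ge T_n^{-1},\qquad
\Big\|\sup_{t\le1/T_n}|W^n_t|\Big\|_q\le CT_n^{-\theta}.
\]
For the current this follows from Proposition \ref{tail} and Lemma \ref{cur}. For the field it follows from \eqref{cont} and Lemma \ref{cur}, with $c(x)=a_n^{-1}(f(\frac{x+1}n)-f(\frac xn))$.

The linear interpolation of $W^n$ on the grid of mesh $T_n^{-1}$ satisfies the Kolmogorov--Chentsov criterion. Its uniform distance to $W^n$ on a bounded interval is $O(T_n^{1/q-\theta})$ in $L^q$. Finally, $\xi_0^n(f)$ converges in law, as we recall below.
\end{proof}

\subsection{The convergence of the semigroups}
Fix a sequence $n\to\infty$. To $\eta$ of law $\nu$ we associate the point measure $\omega^n=\sum_{x:\eta(x)\ne0}\delta_{(x/n,\eta(x)/a_n)}$. Notice that
\[
\pi_n(m):=na_n\,p(a_nm)\longrightarrow\pi(m)
\]
locally uniformly on $\bb M$; in (ZR) we only evaluate $\pi_n$ when $a_nm$ is an integer. It is classical that $\omega^n$ converges in law to $\omega$, see \cite[Chapters 6 and 7]{Res}. By Skorokhod's representation we construct $\omega$ and configurations $\eta^n$ of law $\nu$ on one probability space, in such a way that $\omega^n\to\omega$ vaguely, almost surely.

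Let $\xi^n(f)$ be the fluctuation field of $\eta^n$. Then $\xi^n(f)\to\xi(f)$ in probability for every test function $f$. Indeed, the compensated contribution of the atoms with $|m|\le\delta$ has variance $O(\delta^{2-\alpha})$. Atoms with $|m|>1/\delta$ appear over the support of $f$ with probability $O(\delta^\alpha)$. The remaining part converges almost surely.

For $h_n\in L^\infty(\nu)$ and $h\in L^\infty(\mu)$, we write $h_n\to h$ if $\sup_n\|h_n\|_\infty<\infty$ and $h_n(\eta^n)\to h(\omega)$ in probability. This notion is stable under sums and products. Let $P^n_t$ be the semigroup of $\eta_{tT_n}$.

\begin{proposition}\label{semi}
If $h_n\to h$, then $P_t^nh_n\to P_th$ for every $t\ge0$.
\end{proposition}

\begin{proof}
Let $\mc R_n=\int_0^\infty e^{-t}P^n_tdt$ and $\mc R=\int_0^\infty e^{-t}P_tdt$. The function $s\mapsto e^{-ts}$ is a uniform limit on $[0,\infty)$ of polynomials in $(1+s)^{-1}$. By the spectral theorem it is enough to prove that $F_n:=\mc R_nh_n\to\mc Rh$.

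Put $\nabla^nF(z)=na_n\nabla_{\lfloor nz\rfloor}F$ and $G_n=\nabla^nF_n$. By \eqref{dir}, the Dirichlet form of $P_t^n$ is $T_n\mc D(F)=E\int(\nabla^nF)^2dz$. Hence, for $\Gamma_n$ in its domain,
\begin{equation}\label{res}
E[F_n\Gamma_n]+E\int G_n\nabla^n\Gamma_n\,dz=E[h_n\Gamma_n].
\end{equation}
We have $\|F_n\|_\infty\le\|h_n\|_\infty$. The choice $\Gamma_n=F_n$ shows that $G_n$ is bounded in $L^2$. Along a subsequence, $F_n(\eta^n)$ and $G_n(\eta^n,\cdot)$ converge weakly in $L^2$. Let $F$ and $G$ be the conditional expectations of the two limits given $\omega$. Then $F$ is bounded.

We claim that $G$ is the weak gradient of $F$. In (ZR), a telescoping sum gives
\[
a_n\big(F_n(\eta+\delta_y)-F_n(\eta+\delta_x)\big)=\int_{x/n}^{y/n}G_n(\eta,z)dz,\qquad x,y\in\bb Z .
\]
In (GL) the same identity holds with $a_n(\partial_{\eta(y)}-\partial_{\eta(x)})F_n$ on the left. Define $w^n_{xy}$, $A_n$ and $B_n$ as in \eqref{AB}, with $\omega^n$ and $\pi_n$ in place of $\omega$ and $\pi$. In (ZR), replace also $\partial_m\varphi$ by $a_n(\varphi(\cdot,m)-\varphi(\cdot,m-a_n^{-1}))$, and likewise for $\psi$.

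Multiply the identity by $w^n_{xy}\varphi_x\psi_y$ and take expectations. The denominator of $w^n_{xy}$ cancels the weights $p(\eta(x))p(\eta(y))$, and its numerator does not depend on $\eta(x)$ or $\eta(y)$. We may therefore sum, or integrate, by parts in these two variables. There are no boundary terms for large $n$. Adding over $x\ne y$ we obtain
\[
E[F_nB_n]=E\int G_nA_n\,dz .
\]
Almost surely $B_n\to B$, and $A_n\to A$ in $L^2(dz)$. Both are bounded by a constant times the square of the number of atoms of $\omega^n$ in a fixed compact set. This number is binomial with bounded mean, so both convergences hold in $L^2$. Passing to the limit we obtain \eqref{ibp}, which is the claim.

By Proposition \ref{HW} and the uniqueness of weak gradients, $F\in\mc H$ and $\nabla F=G$. Let $\Gamma=\Phi(\xi(f_1),\dots,\xi(f_k))$ be a cylinder function, and let $\Gamma_n=\Phi(\xi^n(f_1),\dots,\xi^n(f_k))$. Then $\Gamma_n\to\Gamma$, and $\nabla^n\Gamma_n\to\nabla\Gamma$ in $L^2$ by Taylor's formula. The limit of \eqref{res} reads
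\[
E[F\Gamma]+\mc E(F,\Gamma)=E[h\Gamma].
\]
Cylinder functions are dense in $\mc H$, so $F=\mc Rh$. Finally,
\[
\|F_n\|^2+\|G_n\|^2=E[h_nF_n]\longrightarrow E[hF]=\|F\|^2+\|G\|^2 .
\]
Since $\liminf\|G_n\|\ge\|G\|$, we get $\limsup\|F_n\|\le\|F\|$. Together with $E[F_nF]\to\|F\|^2$, this shows that $F_n\to F$ in $L^2$. The limit does not depend on the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $0=t_0<\dots<t_k$. For each $i$, let $h^i_n$ be a fixed bounded continuous function of finitely many $\xi^n(f)$, and let $h^i$ be the same function of the $\xi(f)$. Then $h^i_n\to h^i$. By the Markov property,
\[
E\prod_{i=0}^kh^i_n(\eta_{t_iT_n})=\int h_n^0\,P^n_{t_1}\big(h^1_n\,P^n_{t_2-t_1}(\cdots h_n^k)\big)\,d\nu .
\]
Applying Proposition \ref{semi} $k$ times, we see that this converges to $E\prod_ih^i(\omega_{t_i})$. The second assertion follows from Proposition \ref{tight}.
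\end{proof}

\subsection{Proof of Theorem \ref{t2}}
We recover the current from the density field by the device of \cite{RV}, used in the same way in \cite{HJV}. Apply \eqref{cont} to $h(x)=f_L(x/n)$. The right-hand side is $J_t(0)$ plus a sum of at most $Ln+1$ currents, with coefficients bounded by $1/(Ln)$. By Lemma \ref{cur},
\[
\limsup_{n\to\infty}\big\|J_t^n-\big(\xi_t^n(f_L)-\xi_0^n(f_L)\big)\big\|_2\le C\sqrt{t/L}.
\]
Theorem \ref{t1} and Fatou's lemma show that $\xi_t(f_L)-\xi_0(f_L)$ is Cauchy in probability as $L\to\infty$. Thus $\mc J_t$ exists, and the finite-dimensional distributions of $J^n$ converge to those of $\mc J$. Propositions \ref{tight} and \ref{tail} now give i) and the upper bound in ii). The increments of $\mc J$ are stationary because those of $J$ are. Self-similarity holds because $T\to\infty$ along the real numbers in i). Since $EJ_t=0$, part iii) follows from i) and ii).

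It remains to prove the lower bound in ii). The idea is that two nearby atoms exchange mass quickly. Let $r>0$ be small, and let $I=(0,r]$, $I'=(r,2r]$. The function
\[
\phi(m,m')=\kappa'(m)\kappa(m')-\kappa(m)\kappa'(m')
\]
is smooth, supported in $(1,2)^2$ and not identically zero. Define
\[
B=\sum_{x_i\in I,\,x_j\in I'}\frac{\phi(m_i,m_j)}{\pi(m_i)\pi(m_j)},\qquad\Gamma=\phi\big(\xi(I),\xi(I')\big).
\]
Let $\mc N$ be the number of pairs of atoms in $I\times I'$ with both masses in $(1,2)$. Then $|B|\le C\mc N$ and $E\mc N\le E\mc N^2\le Cr^2$. For $F\in\mc H$, \eqref{weak} and Mecke's formula give
\begin{equation}\label{hminus}
|E[BF]|=\Big|E\sum_{x_i\in I,\,x_j\in I'}\frac{\kappa(m_i)\kappa(m_j)}{\pi(m_i)\pi(m_j)}\int_{x_i}^{x_j}\nabla F(z)dz\Big|\le Cr^{3/2}\mc E(F)^{1/2}.
\end{equation}

We have $P(\xi(I)>1)\le Cr$, and $\xi(I)$, $\xi(I')$ are independent. Hence $\|\Gamma\|\le Cr$, and by the spectral theorem $\mc E(P_t\Gamma)\le Cr^2/t$. Take $t=\vartheta r$, where $\vartheta$ is a constant. By \eqref{hminus}, $|E[BP_t\Gamma]|\le C\vartheta^{-1/2}r^2$. On the other hand, by Mecke's formula,
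\[
E[B\Gamma]=r^2\iint\phi(m,m')\,E\phi\big(m+\xi(I),m'+\xi(I')\big)\,dm\,dm'=r^2\Big(\iint\phi^2+o(1)\Big)
\]
as $r\to0$. We fix $\vartheta$ large and obtain $c_0>0$ such that, for all small $r$,
\[
E\big[B(\omega_0)\big(\Gamma(\omega_0)-\Gamma(\omega_t)\big)\big]\ge c_0r^2 .
\]

Let $\mc A$ be the event that $|\xi_t(I)-\xi_0(I)|>2\delta$ or $|\xi_t(I')-\xi_0(I')|>2\delta$. Since $\phi$ is bounded and Lipschitz, the left-hand side of the last inequality is at most $C\delta r^2+CrP(\mc A)^{1/2}$. We fix $\delta$ small and get $P(\mc A)\ge cr^2$.

By the continuity relation, $\xi^n_t(I)-\xi^n_0(I)$ is the difference of two variables distributed as $J_t^n$, and the same is true for $I'$. Letting $n\to\infty$ we find that $P(\mc A)\le4P(|\mc J_t|\ge\delta)$. By self-similarity,
\[
P\big(|\mc J_1|\ge\delta(\vartheta r)^{-H}\big)\ge cr^2\qquad\text{for all small }r .
\]
As $2/H=4+2\alpha$, this is the required bound. \qed

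\section{Discussion and generalizations}\label{s5}

\subsection*{Other conservative dynamics}
The identification of the limit uses three properties of the microscopic model: the product form of $\nu$, the convergence $\pi_n\to\pi$, and the expression \eqref{dir} for the Dirichlet form. It needs neither a spectral gap estimate nor monotonicity. Proposition \ref{HW} concerns the stable noise alone, so it is available for any other approximation of $\mc E$. Theorems \ref{t1} and \ref{t2} already show that a zero-range process and a Ginzburg--Landau model with the same tails have the same limits.

\subsection*{The range of exponents}
As $\alpha$ decreases from $2$ to $0$, the Hurst index increases from the classical value $\frac14$ to the value $\frac12$ of a free particle. For $g(k)=1+\frac bk$ our results cover the whole range $2<b<3$, in which the critical density is finite and the variance is a divergent power. They also cover $1<b\le2$, where the density of $\nu$ is infinite. The borderline case $b=3$ and non-stationary initial conditions are not treated here. We also do not know whether the $\epsilon$ can be removed from the upper bound in Theorem \ref{t2} ii).

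\end{document}
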